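# An arithmetic fundamental lemma for endoscopy

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $G$ be an unramified reductive group over a non-archimedean local field $F$ whose residue field has $q$ elements, and let $H$ be an unramified endoscopic group of $G$, attached to a character $\kappa$. For matching regular semisimple classes $a$ and $a_H$ in the Lie algebras, the fundamental lemma of Langlands and Shelstad reads
$$O^\kappa_a=q^r\,SO_{a_H},\tag{$*$}$$
where $r$ is the valuation of a resultant. Laumon and Rapoport [La-Ra] studied $(*)$ for unitary groups through varieties of lattices over the residue field. The identity was then proved by Laumon and Ngô for unitary groups [La-Ng] and by Ngô in general [Ng].

The orbital integrals in $(*)$ also count fixed points in the generic fibres of Rapoport–Zink spaces. In the integral model the fixed locus carries a virtual class of dimension one, the derived CM cycle of W. Zhang [ZhW]. Its horizontal components have complex multiplication by orders which need not be maximal, and it may have vertical components. After its degree, the next invariant of this cycle is its *height* with respect to the Hodge bundle.

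Such heights are the local geometric terms of the arithmetic Lefschetz trace formula proposed by Chen, Lu and Zhang [Ch]. The spectral side of that formula involves derivatives of adjoint $L$-functions; over function fields it has been studied by Z. Wang [Wa]. To stabilize the formula one needs an analogue of $(*)$ for heights. We formulate this analogue as
$$\sum_b\kappa(b)\,\mathrm{ht}_G(\mu,a,b)=q^r\sum_{\mu_H}\sum_b\kappa(b)\,\mathrm{ht}_H(\mu_H,a_H,b).\tag{$**$}$$
Here $\mu$ is the minuscule coweight defining the Rapoport–Zink space, $\mu_H$ runs through the classes of coweights of $H$ in the class of $\mu$, and $b$ runs through the isocrystals for the centralizer torus. The heights have a canonical normalization, and with it there is no correction term. As far as we know, $(**)$ has not been stated before.

Our main result (Theorem 3.1) is that **$(**)$ holds over $F=\mathbb F_q((\varpi))$ for every unramified $G$, every $H$, every minuscule $\mu$ and every elliptic class**, provided that the characteristic exceeds $\dim G+1$. This covers unitary groups of any signature, the Siegel case, and the types $E_6$ and $E_7$. Most of these spaces have no special divisors, so the arithmetic fundamental lemma of [ZhW] gives no access to their heights. We also prove that the stable height depends on $\mu$ only through its Dynkin index (Theorem 3.2). Over $p$-adic fields we prove $(**)$ for unitary groups of signature $(1,n-1)$, for all $n$ and all odd $p$ (Theorem 10.2). The general $p$-adic case remains a conjecture.

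Part I defines the heights and states the results. Part II contains the proofs in equal characteristic. There we realize the CM cycles as intersections of a Hecke correspondence on the Hitchin space with the graph of Frobenius. This construction goes back to [Ng-Ng], and its use for intersection numbers to Yun and Zhang [Yu-Zh]. Ngô's support theorem reduces the comparison of $G$ and $H$ to a computation on an abelian variety, in the manner of [Yu2]. The result is an identity of global heights, to which every place contributes. To isolate one place we compare each CM point with a shtuka for a torus, and show that all unwanted terms cancel because of a single identity on roots (Lemma 6.1).

Part III treats $p$-adic fields. It combines the arithmetic fundamental lemma with the rank computation of [La-Ra, Proposition 6.2] and with the germ expansion by which Xiao [Xi] deduced $(*)$ for unitary groups (see also [Ca-Cu]).

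**Contents**

Part I. 1. Virtual curves and their degrees. 2. CM cycles in Rapoport–Zink spaces. 3. Statement of the main theorems.

Part II. 4. Passage to a global curve. 5. Hitchin shtukas. 6. The global identity. 7. Uniformization. 8. Norms coming from the torus. 9. Proof of the main theorems.

Part III. 10. Unitary groups over $p$-adic fields. 11. Remarks and examples.

# PART I

## 1. Virtual curves and their degrees

Let $\mathfrak O$ be a complete discrete valuation ring with algebraically closed residue field. Let $Y$ be a proper Deligne–Mumford stack over $\mathfrak O$ with étale generic fibre. Suppose given an unramified morphism from $Y$ to a smooth $\mathfrak O$-stack $N$, or a closed immersion of the completion of $Y$ into a formally smooth, locally noetherian formal scheme $N$. We set
$$[Y]^{\rm vir}=\{c(T_{N/\mathfrak O})\cap s(Y,N)\}_1\in \mathrm{CH}_1(Y)_{\mathbb Q}.\tag{1.1}$$
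This is the one-dimensional part of Fulton's canonical class. Comparing two choices of $N$ with their product shows that it does not depend on $N$ ([Fu], 4.2.6). The comparison matches the irreducible components of the normal cones, so each component makes an intrinsic contribution to (1.1). If $Y$ is the fixed locus of an automorphism of $N$, then (1.1) is the intersection product of its graph with the diagonal ([Fu], 6.1).

We may write $[Y]^{\rm vir}=\sum_z[\bar z]+V$, where $z$ runs through the points of the generic fibre and $V$ is vertical. Let $K_z$ be the field of $z$. A $\mathbb Q$-line bundle $\mathcal L$ on $Y$ gives a lattice $\mathcal L_z$ over $\mathcal O_{K_z}$. A *norm* on $\mathcal L$ is a second choice of lattices $\mathcal L'_z$ in the same lines, rational exponents being allowed. The *degree of $\mathcal L$ relative to this norm* is
$$\sum_z\mathrm{length}(\mathcal L_z:\mathcal L'_z)+\deg(\mathcal L|V)\in\mathbb Q.\tag{1.2}$$
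Points of stacks are weighted by the inverse of their number of automorphisms.

## 2. CM cycles in Rapoport–Zink spaces

Let $k=\mathbb F_q$, of characteristic $p$, let $\mathcal O=k[[\varpi]]$, and let $F$ be its field of fractions. Let $\breve F$ be the completed maximal unramified extension, with ring of integers $\breve{\mathcal O}$ and Frobenius $\sigma$.

Let $G$ be a connected reductive group over $\mathcal O$. It is given by a coweight lattice $\Lambda$, a root system $\Phi$ with Weyl group $W$, and a pinned automorphism $\theta$. In Parts I and II we assume
$$p>\dim G+1.$$
We fix a symmetric bilinear form $Q$ on $\Lambda_{\mathbb Q}$ invariant under $W$ and $\theta$.

Let $\mu\in\Lambda$ be minuscule, that is, $|\langle\alpha,\mu\rangle|\le1$ for all $\alpha\in\Phi$. Modifications of type $\mu$ are parametrized by a flag variety $\mathrm{Fl}_\mu$. The fixed points of a maximal torus in $\mathrm{Fl}_\mu$ are indexed by the $\lambda\in W\mu$. Let $\mathcal L$ be the equivariant $\mathbb Q$-line bundle whose fibre at $\lambda$ has weight $Q(\lambda,\cdot)$.

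Let $S$ be a scheme over $\breve{\mathcal O}$ on which the image $\zeta$ of $\varpi$ is nilpotent. A local shtuka of type $\mu$ over $S$ is a $G$-torsor $\mathcal E$ over $\mathcal O_S[[\varpi]]$, identified with a modification of $\sigma^*\mathcal E$ of type $\mu$ along $\varpi=\zeta$. For $b\in G(\breve F)$, local shtukas with a quasi-isogeny to $(G,b\sigma)$ are classified by a formally smooth formal scheme $\mathcal N(\mu,b)$ over $\breve{\mathcal O}$ ([Ha-Vi], [Ar-Ha]). The flag in $\sigma^*\mathcal E|_{\varpi=\zeta}$ defines on it a $\mathbb Q$-line bundle, the Hodge bundle, again denoted $\mathcal L$.

Put $\mathfrak c=\mathfrak g/\!/G$. Let $a\in\mathfrak c(\mathcal O)$ be generically regular semisimple. Let $\gamma\in\mathfrak g(\mathcal O)$ be its Kostant representative and $T\subset G_F$ the centralizer of $\gamma$. The group $B(T)$ of $\sigma$-conjugacy classes in $T(\breve F)$ is the group of Galois coinvariants of $X_*(T)$ [Ko].

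For $b\in T(\breve F)$, the element $\gamma$ defines a section of $\mathrm{ad}(\mathcal E)[1/\varpi]$ over $\mathcal N(\mu,b)$. Let
$$Y(\mu,a,b)\subset\mathcal N(\mu,b)$$
be the closed locus where this section lies in $\mathrm{ad}(\mathcal E)$. The group $T(F)$ acts on it. For classical groups it is the fixed locus of a Cayley transform of $\gamma$. We call $a$ *elliptic* if $T$ is anisotropic; then $B(T)$ is finite.

**PROPOSITION 2.1.** — *If $a$ is elliptic, $Y(\mu,a,b)$ is the completion of a proper algebraic space over $\breve{\mathcal O}$ with étale generic fibre.*

This will be proved in §7.

Let $z$ be a point of the generic fibre. The period isomorphism ([Ge-La], [Ha-Vi]) trivializes $\sigma^*\mathcal E|_{\varpi=\zeta}$ over $K_z$. The flag becomes a $T$-fixed point $\lambda$ of $\mathrm{Fl}_\mu$, which we call the *type* of $z$. The line $\mathcal L_z\otimes K_z$ becomes the fibre of $\mathcal L$ at $\lambda$.

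Consider the apartment of $T$ in the extended building of $G$ over a splitting field. The inertia group and $b\sigma$ act on it by affine transformations. Since $T$ is anisotropic, they have a unique common fixed point $y_b$. Over a finite extension, $y_b$ is a translate of the origin. It therefore defines an integral model of $(\mathrm{Fl}_\mu,\mathcal L)$, and so a norm on $\mathcal L|Y(\mu,a,b)$. We call this the *canonical norm*.

**DEFINITION 2.2.** — *For $a$ elliptic, $\mathrm{ht}_G(\mu,a,b)$ is the degree of $\mathcal L$ on $[Y(\mu,a,b)]^{\rm vir}$ relative to the canonical norm.*

It depends only on the class of $b$ in $B(T)$, and it is zero if $Y(\mu,a,b)$ is empty.

## 3. Statement of the main theorems

Fix a prime $\ell\neq p$. Let $\kappa:\Lambda\to\overline{\mathbb Q}_\ell^\times$ be a character. Put $\Phi_H=\{\alpha\in\Phi:\kappa(\alpha^\vee)=1\}$, with Weyl group $W_H$. Let $\theta_H\in W\theta$ fix $\kappa$ and preserve the positive roots of $\Phi_H$. These data define the endoscopic group $H$ and a finite map $\mathfrak c_H\to\mathfrak c$. The discriminant divisors satisfy $\Delta_G=\Delta_H+2\mathfrak R$, where $\mathfrak R$ is the resultant divisor ([Ng], §1.10).

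Let $a_H\in\mathfrak c_H(\mathcal O)$ have generically regular semisimple image $a$, and let $r$ be the intersection number of $a_H$ with $\mathfrak R$. The centralizer of the Kostant representative of $a_H$ is the same torus $T$, and $\kappa$ is a character of $B(T)$. For $H$ we use the same form $Q$.

**THEOREM 3.1.** — *If $a$ is elliptic, then for every minuscule $\mu$*
$$\sum_{b\in B(T)}\kappa(b)\,\mathrm{ht}_G(\mu,a,b)=q^r\sum_{\mu_H\in W_H\backslash W\mu}\ \sum_{b\in B(T)}\kappa(b)\,\mathrm{ht}_H(\mu_H,a_H,b).$$

Define the *stable height* by $\mathrm{Sh}_G(\mu,a)=\sum_b\mathrm{ht}_G(\mu,a,b)$. For fixed $\mu_H$, the character $\kappa$ is constant on the classes $b$ which contribute to the right-hand side. That side is therefore a linear combination of stable heights for $H$.

**THEOREM 3.2.** — *Let $\mu_1,\dots,\mu_s$ be minuscule and let $n_1,\dots,n_s$ be rational numbers with $\sum_in_i\sum_{\lambda\in W\mu_i}\lambda\otimes\lambda=0$. Then for every elliptic $a$*
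$$\sum_in_i\,\mathrm{Sh}_G(\mu_i,a)=0.$$
*In particular, if $G$ is absolutely almost simple and $Q\ne0$, the quotient of $\mathrm{Sh}_G(\mu,a)$ by $\sum_{\lambda\in W\mu}Q(\lambda,\lambda)$ is the same for all minuscule $\mu\neq0$.*

Both theorems will be proved in §9.

**CONJECTURE 3.3.** — *The same identities hold for Rapoport–Zink spaces over $p$-adic fields.*

# PART II

In this part, $\pm$ denotes a sign which depends only on conventions. Each such sign is the same for $G$ and for $H$, and its value plays no role.

## 4. Passage to a global curve

**LEMMA 4.1.** — *The spaces and heights in Theorems 3.1 and 3.2, and the integer $r$, do not change if $a_H$ is replaced by a sufficiently close element.*

*Proof.* The map $\mathrm{Lie}\,T\to\mathfrak c_H$ is étale at $\gamma$. So a nearby element is the characteristic of some $\gamma'\in\mathrm{Lie}\,T$ close to $\gamma$. Then $\gamma'$ is integral and congruent to $\gamma$, hence regular and $G(\mathcal O)$-conjugate to its Kostant representative.

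The centralizers of $\gamma$ and $\gamma'$ over $\mathcal O$ are flat with the same generic fibre, so they are one group scheme $J$. If $\gamma$ lies in $\mathrm{ad}(\mathcal E)$, then $J$ acts on $\mathcal E$ ([Ng], 2.1.1), and so $\gamma'\in\mathrm{Lie}\,J$ lies in $\mathrm{ad}(\mathcal E)$. The converse holds by symmetry. Thus $Y$, $T$ and $y_b$ are unchanged. The same argument applies to $H$, and $r$ is clearly locally constant. ∎

Let $m$ be the order of $\theta_H$. It is prime to $p$, because $p>\mathrm{rk}\,\Lambda+1$, and $\theta^m=1$. A $\mathbb Z/m$-torsor $X'$ over a curve $X$ defines forms of $G$ and $H$ over $X$, which we denote by the same letters. For a divisor $D$, let $\mathfrak c_{H,D}$ be the twist of $\mathfrak c_H$ by $\mathcal O(D)$.

**PROPOSITION 4.2.** — *There exist*

- *a smooth projective geometrically connected curve $X/k$, of genus $g$, with two rational points $v$ and $\infty$,*
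- *a $\mathbb Z/m$-torsor $X'\to X$, split at $\infty$ and with Frobenius element $1\in\mathbb Z/m$ at $v$,*
- *an even divisor $D$ of degree $>2g$,*

*and a section of $\mathfrak c_{H,D}$ with the following properties.*

(i) *At $v$ it is as close as we wish to $a_H$.*

(ii) *Its value at $\infty$ comes from a $G$-regular $k$-point of the split Cartan subalgebra.*

(iii) *Outside $v$ it meets $\Delta_H+\mathfrak R$ with multiplicities at most $1$.*

(iv) *Near this section, the locus in the Hitchin base of $H$ where the $\delta$-invariant equals $\delta$ has codimension at least $\delta$.*

*Proof.* By the Grunwald–Wang theorem, $\mathbb P^1$ has a cyclic cover of degree $m$ which is inert at $0$ and split at $1$. Choose a function $h$ with simple zeros at its branch points and with $h(0)=h(1)=1$. Let $X$ be the curve $y^m=h$. By Abhyankar's lemma the cover becomes étale over $X$. Take for $v$ and $\infty$ the points with $y=1$ above $0$ and $1$.

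Choose a separable map $t:X\to\mathbb P^1$ whose set of poles $\Sigma$ contains $v$ and $\infty$. Take $\Sigma$ so large that, over $\mathrm{Spec}\,A=X-\Sigma$, the scheme $\mathfrak c_H$ is a graded affine space and $\Delta_H+\mathfrak R$ has an equation $\phi$. Put $D=2N\,t^*(\infty)$.

At every place $w$ the Cartan subalgebra of $H$ has a $G$-regular rational vector, since it cannot be covered by $|\Phi|/2<q$ proper subspaces. Impose (i), (ii), and a $G$-regular value at the other points of $\Sigma$. By Riemann–Roch, these conditions define a subset of a box in the $k[t]$-module $A^{\mathrm{rk}\,\Lambda}$, with density bounded below as $N\to\infty$.

For large $N$, the conditions $\mathrm{ord}_w\phi\le1$ at finitely many further places are independent of these and of each other. Their densities are positive and equal to $1-O(q_w^{-2})$, so their product is bounded below. The norm of $\phi$ to $k(t)$ is a squarefree polynomial. By [Po], Lemma 7.1, the set where it is divisible by the square of a prime of degree $\ge M$ has upper density tending to $0$ with $1/M$. Hence sections satisfying (i)–(iii) exist for all large $N$.

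By (iii), the $\delta$-invariant of such a section is its local invariant at $v$, which does not depend on $N$. Strata with bounded $\delta$ have codimension $\ge\delta$ once $\deg D$ is large ([Ng], 5.7.2). Since $\delta$ is upper semicontinuous, (iv) follows. ∎

From now on $a_H$ denotes this section and $a$ its image. Let $S$ be a finite set of places containing $v$ and the zeros of the discriminant of $a$, but not $\infty$. Put $U=X-S$.

Over $U$, the regular centralizers of $a$ and $a_H$ are the same torus $T$. By (ii), its geometric and arithmetic monodromy groups coincide. We call this group $\Gamma$. It contains the decomposition group at $v$, so
$$\Lambda^\Gamma=0.\tag{4.3}$$

## 5. Hitchin shtukas

Let $f:\mathcal M\to\mathcal A$ be the Hitchin fibration of $G$ for the divisor $D$. Here $\mathcal A$ is the anisotropic Hitchin base, with a regular lift at $\infty$ added to the data. The points of $\mathcal M$ will be called *pairs*. By (4.3), $a$ is a point of $\mathcal A(k)$. We use the following results of [Ng], §§4.3, 4.14–4.17, 6.1–6.4, 7.5 and 7.8.

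**(5.1)** The stack $\mathcal M$ is smooth and Deligne–Mumford, and $f$ is proper of relative dimension $d_G$. The Picard stack $\mathcal P$ of torsors under the regular centralizer $J$ acts on $\mathcal M$. The Kostant section $e$ identifies $\mathcal P$ with the open substack of regular pairs, which is dense in each fibre. Over the closed subscheme $\mathcal A_H\subset\mathcal A$ there is a surjection $\mathcal P\to\mathcal P_H$ with affine kernel, and $d_G-d_H=\deg a_H^*\mathfrak R$.

**(5.2)** Modification at $\infty$ by $\nu\in\Lambda$ gives a section $p_\nu$ of $\mathcal P$. In this way $\Lambda$ acts on the perverse cohomology sheaves of $Rf_*\overline{\mathbb Q}_\ell$, through a finite quotient. Near $a$, their $\kappa$-parts are supported on $\mathcal A_H$, and are the intermediate extensions of their restrictions to any dense open subset of $\mathcal A_H$. This uses 4.2 (iv). At a general point $a'$ of $\mathcal A_H$, the stack $\mathcal P^0_{H,a'}$ is an abelian variety up to a finite gerbe, and
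$$\dim H^*(\mathcal M_{a'})_\kappa=\dim H_*(\mathcal P^0_{H,a'}).$$

**(5.3)** At a closed point $a'$, the cohomology of $\mathcal M_{a'}$ is free over the homology of the abelian part of $\mathcal P^0_{a'}$, acting through a quasi-section.

Let $\mathrm{Hk}$ classify triples $(x,\mathcal E_0,\mathcal E_1)$, where $x\in X'$ and the pair $\mathcal E_1$ is a modification of type $\mu$ of the pair $\mathcal E_0$ at $x$. Let $h_0,h_1:\mathrm{Hk}\to\mathcal M$ be the two projections. The flag in $\mathcal E_0|_x$ defines $\mathcal L$ on $\mathrm{Hk}$. For $H$ we always take the disjoint union of these stacks over $\mu_H\in W_H\backslash W\mu$.

The evaluation map $\mathcal M\times X\to[\mathfrak g_D/G]$ is smooth. This follows from the proof of [Ng], 4.14.1, with $D-x$ in place of $D$. The stack $\mathrm{Hk}$ is the pullback of $[\mathfrak p_D/P]$, where $P$ is the parabolic subgroup attached to $\mu$. It is therefore smooth over $X'$, and in $K$-theory
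$$T_{\mathrm{Hk}/X'}=h_0^*T_{\mathcal M}+T_{\rm Fl}-T_{\rm Fl}(D).\tag{5.4}$$

Let $\Omega$ be the multiset $\coprod_{i\in\mathbb Z/m}\theta^iW\mu$. Over $U$, the Kostant section identifies pairs of characteristic $a$ with $T$-torsors. Their modifications at the points of $X'$ above a given point of $U$ are then indexed by their types $\lambda\in\Omega$. This description is the same for $G$ and $H$.

The fibres $h_0^{-1}(e)$ and $h_1^{-1}(e)$ are finite flat curves over $X$. Put
$$\rho_G(\lambda)=\tfrac14\sum_{\alpha\in\Phi,\ \langle\alpha,\lambda\rangle=1}Q(\alpha^\vee,\alpha^\vee).$$
This is $Q(\lambda,\rho^\vee)$ for any positive system making $\lambda$ dominant.

**LEMMA 5.5.** — *Let $C$ be a component of type $\lambda$ of one of these curves. Then $\deg(\mathcal L|C)/\deg(C/X)$ equals $\pm\rho_G(\lambda)\deg D$ for $h_0^{-1}(e)$, and $\pm\rho_G(\lambda)\deg D\pm Q(\lambda,\lambda)(2g-2)$ for $h_1^{-1}(e)$.*

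*Proof.* The bundle underlying $e$ is induced from $\mathcal O(D/2)$ by $\pm2\rho^\vee$. A Borel subalgebra containing a point of the Kostant slice is opposite to the fixed Borel subalgebra used to define the slice. So the torus torsor of a Borel reduction of $e$ is again induced from $\mathcal O(D/2)$ by $\pm2\rho^\vee$. This gives the first formula. The Levi torsors of the flags in $\mathcal E_0|_x$ and $\mathcal E_1|_x$ differ by the twist by $\mu(\omega_X)^{\pm1}$, which gives the second. ∎

For $\nu\in\Lambda$, pull back $(h_0,h_1):\mathrm{Hk}\to\mathcal M\times\mathcal M$ along $(\mathrm{Frob},p_\nu):\mathcal M\to\mathcal M\times\mathcal M$. The result is a disjoint union indexed by $\mathcal A(k)$. Let $Z(\nu)$ be the part over $a$. It is proper over $X'$, and it is étale over $U$ because Frobenius has zero differential.

Its refined intersection class is $\{c(h_0^*T_{\mathcal M})\cap s(Z(\nu),\mathrm{Hk})\}_1$. Over the completed local ring at any $x\in X'(\bar k)$, the bundle $\mathcal O(D)$ is trivial. By (5.4), the class restricts there to the class (1.1). We denote it by $[Z(\nu)]^{\rm vir}$.

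Choose $\Lambda_0\subset\Lambda$ of finite index which maps to zero in the coinvariants $\Lambda_\Gamma$ and acts trivially in (5.2), for both $G$ and $H$. Fix representatives of $\Lambda/\Lambda_0$ and set
$$I_G=\sum_{\nu\in\Lambda/\Lambda_0}\kappa(\nu)\deg\bigl(c_1(\mathcal L)\cap[Z(\nu)]^{\rm vir}\bigr).$$

## 6. The global identity

**LEMMA 6.1.** — *For $\alpha\in\Phi-\Phi_H$ we have*
$$\sum_{\lambda\in\Omega,\ \langle\alpha,\lambda\rangle=1}\kappa(\lambda)=0,$$
*and likewise with $\kappa^{-1}$ in place of $\kappa$.*

*Proof.* The vector $u=\sum_{\lambda\in\Omega}\kappa(\lambda)\lambda$ is fixed by $\Gamma$, so it is zero. The map $\lambda\mapsto\lambda-\alpha^\vee$ is a bijection from the $\lambda$ with $\langle\alpha,\lambda\rangle=1$ to those with $\langle\alpha,\lambda\rangle=-1$. Hence $\langle\alpha,u\rangle$ is the sum in question multiplied by $1-\kappa(\alpha^\vee)^{-1}\neq0$. ∎

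**PROPOSITION 6.2.** — *We have $I_G=q^{d_G-d_H}I_H$.*

*Proof.* (a) Let $A=h_{0!}\circ c_1(\mathcal L)\circ h_1^*$, an endomorphism of $Rf_*\overline{\mathbb Q}_\ell$. The Lefschetz formula of [Yu-Zh], Proposition A.12, expresses the degree of $\mathcal L$ on $[Z(\nu)]^{\rm vir}$ as the trace of $A\circ p_{-\nu}^*\circ\mathrm{Frob}$ on $H^*(\mathcal M_a)$.

Summing over $\nu$ projects onto the $\kappa^{\pm1}$-part. Both characters define $H$, and we write $\kappa$. Thus $I_G/[\Lambda:\Lambda_0]$ is the trace of $A_\kappa\circ\mathrm{Frob}$ on the stalk at $a$ of the $\kappa$-part of the perverse cohomology, where $A_\kappa$ is the corresponding diagonal block of $A$. The same holds for $H$, which is its own endoscopic group for $\kappa$.

By (5.2), it suffices to identify the two graded local systems, with their operators, over a dense open subset of $\mathcal A_H$. The identification must be defined over $k$, and involve the twist $(d_G-d_H)$ and an even shift.

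(b) Fix a general closed point of $\mathcal A_H$ and omit it from the notation. Poincaré duality, extension by zero and projection give a map
$$\Psi:H_j(\mathcal P^0)=H_c^{2d_G-j}(\mathcal P^0)(d_G)\longrightarrow H^{2d_G-j}(\mathcal M)_\kappa(d_G).$$
It is $H_*(\mathcal P^0)$-linear, and $\Psi(1)\neq0$.

By (5.2) and (5.3), the target is free of rank one over the homology of the abelian part. It is therefore generated by the top class $\Psi(1)$, and it is pure. The homology of the toric part has lower weight, so in positive degrees it acts by zero. Hence $\Psi$ induces isomorphisms
$$H_j(\mathcal P_H^0)\xrightarrow{\ \sim\ }H^{2d_G-j}(\mathcal M)_\kappa(d_G).\tag{6.3}$$
They are defined in families and over $k$.

(c) We compute $A_\kappa$ through (6.3). Let $C^\sharp=h_1^{-1}(e)$, let $C$ be its normalization, and let $C^\circ$ be the part over the regular semisimple locus. We have $h_1^{-1}(\mathcal P)=\mathcal P\times C^\sharp$. On $\mathcal P\times C^\circ$ the map $h_0$ is smooth and has the form $(P,c)\mapsto P\cdot j(c)$, where $j:C^\circ\to\mathcal P$ is the Abel–Jacobi map.

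On a component of type $\lambda$, translation by $P\in\mathcal P$ multiplies $\mathcal L$ by the line bundle attached to $P$ and to the character $\chi=Q(\lambda,\cdot)$ of $T$. This line bundle has three properties.

- It depends only on the image of $P$ in $\mathcal P_H$.
- It has degree zero. Indeed, on the cameral curve its degree is a monodromy invariant linear function of $\chi$.
- It is multiplicative in $P$. Since $H^*(\mathcal P^0)$ has no primitive classes of degree $2$, the class $c_1(\mathcal L)$ has no component in $H^2(\mathcal P)\otimes H^0(C^\sharp)$.

By the last property, $c_1(\mathcal L)$ lifts to a class $\tilde c$ with compact support in the direction of $C^\circ$. Consequently
$$A_\kappa\Psi(\xi)=\Psi\bigl(h_{0*}((\xi\times[C^\circ])\cap\tilde c)\bigr),$$
where classes on other components of $\mathcal P$ are translated to $\mathcal P^0$ and weighted by $\kappa^{\pm1}$.

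By (b), we may push the class inside $\Psi$ forward to $\mathcal P_H$. There $j$ extends to $C$, and we may replace $(C^\circ,\tilde c)$ by $(C,c_1(\mathcal L))$. The Künneth components of $c_1(\mathcal L)$ of bidegrees $(1,1)$ and $(0,2)$ now give
$$A_\kappa=A^\flat+c_G.\tag{6.4}$$
The operator $A^\flat$ involves only $C$, the map $C\to\mathcal P_H$ and the torus torsor. It is therefore the same for $G$ and $H$. By Lemma 5.5, the scalar $c_G$ is
$$c_G=\sum_{\lambda\in\Omega}\kappa(\lambda)^{\pm1}\bigl(\pm\rho_G(\lambda)\deg D\pm Q(\lambda,\lambda)(2g-2)\bigr).$$
By Lemma 6.1 the roots outside $\Phi_H$ contribute nothing, so $c_G=c_H$. ∎

## 7. Uniformization

Let $\Xi(\nu)$ be the set of isomorphism classes of $T$-torsors $\mathcal F$ on $U\otimes\bar k$ with an isomorphism $\mathrm{Frob}^*\mathcal F\simeq p_\nu\mathcal F$. Such an object has automorphism group $T(U)$, and it has local invariants $b_w\in B(T_{F_w})$ for $w\in S$. We fix the sign in the definition of $p_\nu$ so that the next statement holds as written.

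**LEMMA 7.1.** — *The number of elements of $\Xi(\nu)$ with given invariants $(b_w)$ is zero unless $\sum_wb_w=\nu$ in $\Lambda_\Gamma$. In that case it is a positive integer independent of $\nu$ and $(b_w)$.*

*Proof.* Let $\mathcal P'$ be the Picard stack of the smooth model $J^0$ of $T$ with connected fibres. It is of finite type, with component group $\Lambda_\Gamma$ ([Ng], §4.10), on which Frobenius acts trivially. Representatives of the $b_w$ define a point $p_b$ of $\mathcal P'$.

By Lang's theorem for the groups $J^0(\breve{\mathcal O}_w)$, the objects in question are the restrictions to $U$ of the solutions of $\mathrm{Frob}^*P\simeq p_\nu p_b^{-1}P$ in $\mathcal P'(\bar k)$. By Lang's theorem for $\mathcal P'$, there are finitely many solutions, and they exist exactly when $p_\nu p_b^{-1}$ lies in the neutral component. Tensor product shows that all the nonempty sets have the same cardinality. ∎

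For $w\in S$ and $b\in B(T_{F_w})$, let $\mathcal X_w(b)$ be the set of $G$-lattices over $\breve{\mathcal O}_w$ which are stable under $b\sigma$ and for which $\gamma$ is integral. Choose Haar measures on the groups $T(F_w)$. Let $O_{G,w}$ be the sum over $b$ of $\kappa(b)$ times the mass of $\mathcal X_w(b)/T(F_w)$. This is the $\kappa$-orbital integral, normalized by the Kostant section. Ngô's theorem ([Ng], 1.11.1) says that
$$O_{G,w}=q_w^{r_w}O_{H,w},\tag{7.2}$$
where $r_w$ is the multiplicity of $a_H^*\mathfrak R$ at $w$. The number $O_{H,w}$ is a stable orbital integral, so it is positive.

For $x\in X'(\bar k)$ above $w$, let $Y_x(b)$ be the space of §2 for the local data at $x$.

**LEMMA 7.3.** — *The completion of $Z(\nu)$ along the fibre over $x$ is*
$$\coprod_{\xi\in\Xi(\nu)}\Bigl[\Bigl(Y_x(b_w)\times\prod_{w'\in S-\{w\}}\mathcal X_{w'}(b_{w'})\Bigr)\Big/\,T(U)\Bigr].$$

*Proof.* The argument is that of [Ra-Zi], Chapter 6. Gluing $\xi$ to the local objects defines a morphism from the displayed stack to the completion. It is an equivalence on $\bar k$-points. It is formally étale, because a Frobenius structure without moving leg is rigid.

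An affine Springer fibre is bounded modulo $T(\breve F_w)$ [Ka-Lu]. For a point of $Y_x(b)$ lying in the translate of this bounded set by $t$, the element $t^{-1}b\sigma(t)$ is bounded. So only finitely many classes $b$ occur, and $Y_x(b)_{\rm red}$ is a union of projective varieties, finite in number modulo $T(F_w)$. By (4.3), $T(U)$ is cocompact in $\prod_{w\in S}T(F_w)$. Hence the reduced source is proper.

The morphism is therefore a surjective closed immersion on reduced stacks. Being formally étale, it is an isomorphism. ∎

At $w=v$ every class $b$ occurs for a suitable $\nu$, with $b_{w'}=1$ at the other places. Since $T(F_v)$ is compact, $Y_x(b)$ is finite étale over the completion of $Z(\nu)$. This proves Proposition 2.1.

Now let $\varphi$ denote either the number of geometric generic points of a given type, or the degree (1.2) relative to a $T(F_w)$-invariant norm on the spaces $Y_x(b)$. By §1, $\varphi$ is a sum over the components of the normal cone. Define $\varphi(Y_x(b)/T(F_w))$ by summing over the orbits of components, each divided by the volume of its stabilizer. Lemmas 7.1 and 7.3 give
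$$\sum_\nu\kappa(\nu)\,\varphi(Z(\nu)_x)=C\cdot\sum_b\kappa(b)\,\varphi\bigl(Y_x(b)/T(F_w)\bigr)\cdot\prod_{w'\in S-\{w\}}O_{G,w'}.\tag{7.4}$$
The constant $C>0$ depends only on $T$, $S$, $\Lambda_0$ and the measures.

Add to $S$ a place $w\neq\infty$ at which $a$ is regular semisimple. The part of $Y_x(b)$ of type $\lambda$ is empty unless $b=\pm\lambda$, and is then $\mathrm{Spf}\,\breve{\mathcal O}_w\times T(F_w)/T(\mathcal O_w)$. So the $\kappa$-weighted number of points of type $\lambda\in\Omega$ of the $Z(\nu)$, above a geometric generic point of $X$, is
$$n_G(\lambda)=C'\kappa(\lambda)^{\pm1}\prod_{w\in S}O_{G,w}.\tag{7.5}$$
Here $C'>0$ is independent of $\lambda$ and $\mu$, and is the same for $G$ and $H$.

## 8. Norms coming from the torus

Let $\tilde X\to X$ be the normalized component of the cameral cover of $X'$ through the chosen point above $\infty$. It is geometrically connected and Galois over $X$, and it splits $T$.

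Let $\mathcal E$ be a pair of characteristic $a$ over a field $K$, and let $\mathcal F$ be its $T$-torsor on $U_K$. For each Borel subgroup $B\supset T$, the generic $B$-reduction of $\mathcal E$ extends over $\tilde X_K$. It gives line bundles $\mathcal E_B(\chi)$, indexed by the characters $\chi$ of $T$. Put
$$\mathcal F(\chi)=\Bigl(\bigotimes_B\mathcal E_B(\chi)\otimes e_B(\chi)^{-1}\Bigr)^{1/|W|}.$$
This $\mathbb Q$-line bundle on $\tilde X_K$ extends the line bundle attached to $\mathcal F$ and $\chi$. It is linear in $\chi$ and Galois equivariant. Wherever $\mathcal E$ is regular, it is the line bundle attached to the $J$-torsor $\mathrm{Isom}(e,\mathcal E)$.

Let $z$ be a point of the generic fibre of $Z(\nu)$. Choose a smooth projective curve $C$ over $k$ whose function field contains the field of $z$, with a lift $\tilde x:C\to\tilde X$ of the leg. Then $z$ has a type $\lambda\in\Lambda$.

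Extend $\mathcal F(\chi)$ to the surface $\tilde X\times C$, and put $\tau=\mathrm{id}\times\mathrm{Frob}_C$. The shtuka structure is a rational isomorphism between $\tau^*\mathcal F(\chi)$ and $\mathcal F(\chi)$. Its divisor consists of the graphs of the conjugates $g\tilde x$, with multiplicities $\pm\langle\chi,g\lambda\rangle$, of a constant divisor above $\infty$, and of fibres over points of $C$. Twisting $\mathcal F(\chi)$ by a divisor $E$ of $C$ changes the last part by $\pm(q-1)E$. So there is a unique extension for which that part vanishes, and we always use this one.

At $z$, the line $\mathcal L$ is the tensor product of $\tau^*\mathcal F(Q(\lambda,\cdot))$, restricted to the graph of $\tilde x$, with the line $\mathcal L|h_0^{-1}(e)$. Both factors now have models over $C$. Their product defines a norm on $\mathcal L$ at every place, which we call the *torus norm*. It is defined over $k$. Above $w\in S$ it depends only on the local shtuka at $w$, so it is $T(F_w)$-invariant.

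**LEMMA 8.1.** — *The degree of this model of $\mathcal L$ on $C$, divided by $\deg(C/X)$, is $\beta(\lambda)\pm\rho_G(\lambda)\deg D$. Here $\beta$ is a quadratic form which is independent of $\nu$ and $\mu$, and is the same for $G$ and $H$.*

*Proof.* The second term comes from Lemma 5.5. For the first, take points $z_i$ of types $\lambda_i$, for either group and any $\nu$ and $\mu$, over a common $(C,\tilde x)$. Suppose that $\sum n_i\lambda_i=0$, and put $\mathcal G(\chi)=\bigotimes\mathcal F_i(\chi)^{n_i}$. The moving legs cancel.

The degree of $\mathcal G(\chi)$ on $\tilde X$, and the degree of the divisor above $\infty$, are $\Gamma$-invariant linear functions of $\chi$. By (4.3) they vanish. So the class of $\mathcal G(\chi)$ in $H^2(\tilde X\times C)$ is fixed by $\tau^*$ and has no component in $H^2(\tilde X)\otimes H^0(C)$. On the other two Künneth components the eigenvalues of $\tau^*$ have absolute values $\sqrt q$ and $q$. Thus $\mathcal G(\chi)$ is numerically trivial.

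It follows that the normalized degree of $\tau^*\mathcal F(\chi)$ on the graph of $\tilde x$ is a bilinear function of $(\lambda,\chi)$ alone. Now take $\chi=Q(\lambda,\cdot)$. ∎

For a place $w$ of $X$, let $E_{G,w}$ be the sum of the degrees (1.2) of $\mathcal L$ on $Z(\nu)_x$ relative to the torus norm. The sum is over $\nu$, with weights $\kappa(\nu)$, and over all $x\in X'(\bar k)$ above $w$.

**LEMMA 8.2.** — *For $w\neq v$ we have $E_{G,w}=E_{H,w}=0$.*

*Proof.* Suppose first that the discriminant of the group under consideration has at most a simple zero at $w$. Then every pair is regular at $w$ ([Ng], §§3.7 and 4.7). Near $w$, the stack $Z(\nu)$ is étale over the curve $h_1^{-1}(e)$, so it has no vertical components. An integral point gives an integral $J$-torsor near the leg, whose Frobenius structure has no vertical divisor. By uniqueness, the torus norm is the integral structure of $\mathcal L$, and (1.2) is zero.

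By 4.2 (iii), this settles every case except that of $G$ at a zero of the resultant. There exactly one pair of roots $\pm\alpha$ vanishes, and $\alpha\notin\Phi_H$.

Let $L\supset T$ be the reductive subgroup over $\mathcal O_w$ with roots $\pm\alpha$. By Luna's slice theorem, $[\mathfrak l/L]\to[\mathfrak g/G]$ is an isomorphism over the formal neighbourhood of $a(w)$. So the shtukas classified by $Y_x(b)$ reduce canonically to $L$. Fix a geometric point of $X$ above $w$, and let $x$ run through the points above it. The spaces $Y_x(b)$ decompose into open and closed pieces, indexed by the orbits of the reflection $s_\alpha$ in $\Omega$. Write
$$Q(\lambda,\cdot)=\chi_0+\tfrac14\langle\alpha,\lambda\rangle\,Q(\alpha^\vee,\alpha^\vee)\,\alpha,$$
where $\chi_0$ is a rational character of $L$. The bundle $\mathcal L$ and its torus norm factor accordingly.

The factor $\chi_0$ contributes zero. Indeed, it comes from a local shtuka for the unramified torus $L/L_{\rm der}$, which is constant on connected components. So it has degree zero on vertical curves. Moreover all the $\mathcal E_B(\chi_0)$ come from this shtuka, so the torus norm is the integral structure. In particular, the pieces with $\langle\alpha,\lambda\rangle=0$ contribute zero.

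The other pieces $Y^\lambda(b)$ are indexed by the $\lambda\in\Omega$ with $\langle\alpha,\lambda\rangle=1$. For two such elements, $\lambda'-\lambda$ is a cocharacter of the connected centre of $L$. Tensoring with a shtuka of type $\lambda'-\lambda$ for this torus gives a $T(F_w)$-equivariant isomorphism
$$Y^\lambda(b)\simeq Y^{\lambda'}\bigl(b\pm(\lambda'-\lambda)\bigr).$$
It preserves the line bundle attached to $\alpha$, together with its torus norm. By (7.4), the total contribution is therefore a constant times $\sum_{\langle\alpha,\lambda\rangle=1}\kappa(\lambda)^{\pm1}$. This is zero by Lemma 6.1. ∎

**LEMMA 8.3.** — *Let $z$ be a point of type $\lambda$ of the generic fibre of $Y_x(b)$, with $x$ above $v$. The relative length of the canonical norm and the torus norm at $z$, divided by $[K_z:\breve F]$, is*
$$\beta_v(\lambda)\pm\tfrac14\sum_{\alpha\in\Phi,\ \langle\alpha,\lambda\rangle=1}Q(\alpha^\vee,\alpha^\vee)\,\mathrm{val}\,\alpha(\gamma).$$
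*Here $\beta_v$ is a quadratic form which is independent of $b$ and $\mu$, and is the same for $G$ and $H$.*

*Proof.* Put $\chi=Q(\lambda,\cdot)$. The period isomorphism commutes with $\gamma$, so it comes from a trivialization of $\tau^*\mathcal F$ at the leg. We compare the norms separately on the two tensor factors of $\mathcal L$. On the fibre of $\mathcal L$ at $\lambda\in\mathrm{Fl}_\mu$, we compare the norm of the origin with the norm of $y_1$. On $\tau^*\mathcal F(\chi)$, we compare our model with the lattice given by the period isomorphism and the vector $y_b-y_1\in\Lambda_{\mathbb Q}$.

Let $o_B$ be the retraction of the origin onto the apartment of $T$ along $B$. If $B$ fixes $\lambda\in\mathrm{Fl}_\mu$, the origin and $o_B$ define the same norm on the fibre. The reduction of $\gamma$ is regular. So, by [GKM], the points $o_B$ for two Borel subgroups separated by the wall of $\alpha$ differ by $\pm\mathrm{val}\,\alpha(\gamma)\cdot\alpha^\vee$. Hence, for the appropriate sign, the point
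$$o_B\pm\tfrac12\sum_{\alpha>_B0}\mathrm{val}\,\alpha(\gamma)\cdot\alpha^\vee$$
does not depend on $B$. It is Galois invariant, so it is $y_1$. Pairing $o_B-y_1$ with $\chi$ gives the second term of the formula.

The vector $y_b-y_1$ is the unique rational lattice in the $T$-isocrystal $b$ which is stable under inertia and Frobenius. It is additive in $b$ and does not involve $G$. As in Lemma 8.1, take points $z_i$ with $\sum n_i\lambda_i=0$ and form $\mathcal G(\chi)$. Its Frobenius structure is an isomorphism over the whole formal disc at $v$. By uniqueness, its reduction is the lattice $\sum n_i(y_{b_i}-y_1)$.

For such an object, the Frobenius equivariant lift of the framing preserves lattices modulo every power of $\zeta$. The period isomorphism of $\mathcal G(\chi)$ is therefore an isometry. So the discrepancy on $\tau^*\mathcal F(\chi)$ is a bilinear function of $(\lambda,\chi)$ alone. ∎

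## 9. Proof of the main theorems

The degree of $\mathcal L$ on $[Z(\nu)]^{\rm vir}$ is the sum of the degrees of the models in Lemma 8.1 and of all the local degrees relative to the torus norm. After summing over $\nu$, only the place $v$ makes a local contribution, by Lemma 8.2. There we pass to the canonical norm by Lemma 8.3. The $m$ points of $X'(\bar k)$ above $v$ are conjugate over $k$, so they contribute equally.

Using (7.4) and (7.5), we obtain
$$\begin{aligned}I_G={}&C'\prod_{w\in S}O_{G,w}\cdot\sum_{\lambda\in\Omega}\kappa(\lambda)^{\pm1}\Bigl(\beta'(\lambda)+\sum_{\alpha\in\Phi,\ \langle\alpha,\lambda\rangle=1}c_\alpha\Bigr)\\&+C''\prod_{w\in S-\{v\}}O_{G,w}\cdot\sum_b\kappa(b)\,\mathrm{ht}_G(\mu,a,b).\end{aligned}\tag{9.1}$$
Here $C''>0$, $\beta'=\beta\pm\beta_v$, and
$$c_\alpha=\tfrac14Q(\alpha^\vee,\alpha^\vee)\bigl(\pm\deg D\pm\mathrm{val}\,\alpha(\gamma)\bigr).$$
The same formula holds for $H$, with $\Phi_H$ in place of $\Phi$ and with a sum over $\mu_H$ in the last line. The constants $C'$, $C''$, $c_\alpha$ and the form $\beta'$ are unchanged.

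*Proof of Theorem 3.1.* By Lemma 6.1, the sum over $\lambda$ in (9.1) is the same for $G$ and $H$. By (7.2) and (5.1), the first line for $G$ is then $q^{d_G-d_H}$ times the first line for $H$. By Proposition 6.2, the same holds for the second lines. The products over $S-\{v\}$ are nonzero, and their ratio is $q^{d_G-d_H-r}$. The theorem follows. ∎

*Proof of Theorem 3.2.* Take $\kappa=1$ and $H=G$, and use the same global data for all the $\mu_i$.

We claim that the operator (6.4) is the sum over $\lambda\in\Omega$ of a quadratic function of $\lambda$. To see this for $A^\flat$, pull back to the cameral curve. The term of $\lambda$ is then built from the $(1,1)$-class, which is linear in $Q(\lambda,\cdot)$, and from the effect of the Abel–Jacobi map on $H_1$, which is linear in $\lambda$. For $c_G$, note that for any even function $\alpha\mapsto u_\alpha$,
$$\sum_{\langle\alpha,\lambda\rangle=1}u_\alpha=\tfrac12\sum_{\alpha\in\Phi}u_\alpha\langle\alpha,\lambda\rangle^2.$$
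This identity also shows that the first line of (9.1) is a sum over $\Omega$ of a quadratic function.

The hypothesis on the $n_i$ is preserved by $\theta$. So the corresponding linear combination of the operators vanishes on a dense open subset, and hence near $a$ by (5.2). Thus the combination of the numbers $I_G$ is zero. The combination of the first lines of (9.1) is also zero, and the second lines give the theorem. ∎

# PART III

## 10. Unitary groups over $p$-adic fields

Now let $F$ be a $p$-adic field with $p$ odd, and let $F'$ be its unramified quadratic extension. Let $E=\prod_{j\in J}E_j$ be an étale $F$-algebra of degree $n$ such that each $E'_j=E_j\otimes F'$ is a field. Let $g\in E'=E\otimes F'$ satisfy $g\bar g=1$ and $E'=F'[g]$.

Put $R=E\cap\mathcal O_{F'}[g]$. For $I\subset J$, let $E_I$, $g_I$ and $R_I$ be the corresponding projections. We write $M^\vee$ for the trace dual of a lattice and $[M:M']$ for relative length. Put
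$$d_I=[R_I^\vee:R_I],\qquad r_I=[R_I\times R_{J-I}:R].$$
Thus $r_I$ is the valuation of the resultant of the characteristic polynomials of $g_I$ and $g_{J-I}$.

For $\alpha\in E^\times$, let $V_\alpha$ be $E'$ with the hermitian form $\mathrm{tr}_{E'/F'}(\alpha x\bar y)$. The pair $(V_\alpha,g)$ depends only on the class of $\alpha$ in $\mathfrak A=E^\times/\mathrm NE'^\times\simeq(\mathbb Z/2)^J$. Put
$$m_I=\mathrm{val}(\mathrm N_{E_I/F}\,\alpha_I)+d_I,\qquad\epsilon_I(\alpha)=(-1)^{m_I}.$$
The summand $E'_I$ of $V_\alpha$ contains a selfdual lattice exactly when $\epsilon_I(\alpha)=1$. Let $O(\alpha)$ be the number of $g$-stable selfdual lattices in $V_\alpha$.

If $\epsilon_J(\alpha)=-1$, we identify $V_\alpha$ with the space of special homomorphisms of the unitary Rapoport–Zink space $\mathcal N$ of signature $(1,n-1)$ [Ku-Ra]. Let $Y=\mathcal N^g$, and let $Z(u)$ be the special divisor of $u\in V_\alpha$. Let $\mathcal L$ be the rank one summand of the Lie algebra of the universal $p$-divisible group. The obstruction to deforming $u$ lies in $\mathcal L$, and $\mathcal O(Z(u))|_{Z(u)}\simeq\mathcal L|_{Z(u)}$ (see [Ho]).

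**LEMMA 10.1.** — *The formal scheme $Y$ is proper over $\mathcal O_{\breve F}$, with finite étale generic fibre.*

*Proof.* The centralizer of $g$ is compact, so $g$ fixes finitely many vertex lattices. Hence $Y_{\rm red}$ is proper.

Consider a formal $\bar k[[t]]$-point of $Y$. Up to isogeny, its $p$-divisible group is a product of groups with complex multiplication by the fields $E'_j$. Each factor is isoclinic at both points of $\mathrm{Spec}\,\bar k[[t]]$, so the group is supersingular throughout. It is then isogenous to a constant group ([Ka], 2.7.1), and the point factors through $\mathcal N_{\rm red}$. Thus $Y$ is $p$-adic.

Finally, the period map is étale, and the fixed points of $g$ on $\mathbb P^{n-1}$ are nondegenerate. ∎

In particular, $Y$ is the union of a finite flat scheme and a proper scheme killed by a power of $p$, and §1 applies.

At a point $z$ of the generic fibre, the period map is a linear map $\mathrm{per}_z:V_\alpha\to\mathcal L_z\otimes K_z$. On its target $E'$ acts through a character $\iota_z$. Let $u$ generate $V_\alpha$ over $E'$, and put $\alpha_u=u\bar u\alpha$. The canonical norm of §2 takes the form
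$$\|\mathrm{per}_z(u)\|=|\iota_z(\alpha_u)|^{1/2},$$
and this formula does not depend on $u$.

Let $\mathrm{ht}(\alpha)$ be the resulting degree (1.2), and put $\mathrm{ht}(\alpha)=0$ if $\epsilon_J(\alpha)=1$. Set
$$SO(g)=\sum_{\alpha\in\mathfrak A}O(\alpha),\qquad \mathrm{Sh}(g)=\sum_{\alpha\in\mathfrak A}\mathrm{ht}(\alpha).$$

**THEOREM 10.2.** — *Let $J=I_1\sqcup I_2$, write $g=(g_1,g_2)$ accordingly, and put $r=r_{I_1}$. Then*
$$\sum_{\alpha\in\mathfrak A}\epsilon_{I_1}(\alpha)\,\mathrm{ht}(\alpha)=(-q)^r\bigl(SO(g_1)\,\mathrm{Sh}(g_2)-\mathrm{Sh}(g_1)\,SO(g_2)\bigr).$$

This is $(**)$ for $H=U(n_1)\times U(n_2)$. The sign $(-1)^r$ appears because $\kappa$ is normalized here as in [La-Ra], and not by the Kostant section.

*Proof.* Let $M$ denote a fractional $R$-ideal in $E$, and put
$$P(\alpha,t)=\sum_{R\subset M\subset\alpha^{-1}R^\vee}t^{[M:R]}.$$
We use two known theorems, in their lattice form, for the pair $(g,u)$ with $u=1\in V_\alpha$.

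- If $\epsilon_J(\alpha)=1$, then $P(\alpha,-1)$ is the number of $g$-stable selfdual lattices containing $u$. This is the Jacquet–Rallis fundamental lemma ([Yu1], [BP]).
- If $\epsilon_J(\alpha)=-1$, then $Z(u)\cdot[Y]^{\rm vir}=-(t\partial_tP)(\alpha,-1)$. This is the arithmetic fundamental lemma ([ZhW], [Mi-Zh], and [ZhZ] for all odd $p$).

The intersection number is usually defined by a derived tensor product. By deformation to the normal cone, the derived fixed locus is a class of dimension at most one with associated cycle $[Y]^{\rm vir}$, so the two definitions agree.

(a) Let $\alpha$ tend to zero, in every factor, within its class in $\mathfrak A$. Equivalently, let $u$ tend to zero in a fixed hermitian space. Then $u$ eventually lies in all the $g$-stable selfdual lattices. The involution $M\mapsto\alpha^{-1}M^\vee$ gives $P(\alpha,t)=t^{m_J}P(\alpha,1/t)$. Hence $P(\alpha,-1)=O(\alpha)$ for both parities of $m_J$.

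For small $u$, the divisor $Z(u)$ contains $Y_{\rm red}$, so its degree on the vertical cycle is the degree of $\mathcal L$. By Grothendieck–Messing theory, its length on $\mathrm{Spf}\,\mathcal O_{K_z}$ is the valuation of $\mathrm{per}_z(u)$. Therefore
$$\bigl(\tfrac12m_J-t\partial_t\bigr)P(\alpha,t)\Big|_{t=-1}=\mathrm{ht}(\alpha)+\sum_{j\in J}e_j\,\mathrm{val}(\alpha_j),\tag{10.3}$$
where the $e_j$ depend only on the class of $\alpha$. When $m_J$ is even, the left side vanishes by the symmetry, and (10.3) holds with $e_j=0$.

(b) Let $\zeta_I(t)=\sum_{B\supset R_I}t^{[B:R_I]}$, the sum being over fractional $R_I$-ideals. This is Yun's zeta function of the order $R_I$ [Yu3]. It is rational, with denominator $\prod_{j\in I}(1-t^{f_j})$, where the residue degrees $f_j$ are odd. We claim that for small $\alpha$
$$P(\alpha,t)=\sum_{I\subset J}(qt)^{r_I}\,t^{m_I}\,\zeta_{J-I}(t)\,\zeta_I(1/t).\tag{10.4}$$

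There are finitely many ideals $M$ up to multiplication by the group $\mathbb Z^J$ generated by uniformizers of the $E_j$. Each orbit contributes to $P$ a weighted sum over $x\in\mathbb Z^J$ of $\psi(x,y)=1_M(x)1_{M^\vee}(y)$, with $y=\alpha/x$. If $\alpha_j$ is small, one of $x_j$ and $y_j$ can be replaced by $0$ without changing $\psi$. So
$$\psi=\psi|_{x_j=0}+\psi|_{y_j=0}-\psi|_{x_j=y_j=0}.$$
Apply this for every $j$ and sum each term as a rational function. Terms of the third kind give zero, since $\sum_{i\in\mathbb Z}t^i=0$ in this sense.

The remaining terms are indexed by the set $I$ of those $j$ with $x_j=0$. The term of $I$ is the sum of $t^{[M:R]}$ over the $M$ for which $B=M\cap E_{J-I}$ contains $R_{J-I}$ and $C=\mathrm{pr}_I(M)$ is contained in $\alpha_I^{-1}R_I^\vee$.

The ideals $M$ with given $(B,C)$ correspond to the elements of $\mathrm{Hom}_R(C,E_{J-I}/B)$. As in [La-Ra], Proposition 6.2, this module has length $r_I$. Indeed, after tensoring with $\mathcal O_{F'}$ it is the kernel of $\phi\mapsto g\phi-\phi g$ on $\mathrm{Hom}(C,B)\otimes F'/\mathcal O_{F'}$, and the determinant of this map is the resultant. Finally,
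$$[M:R]=r_I+[B:R_{J-I}]+m_I-[C^\vee:\alpha_IR_I].$$
This proves (10.4).

(c) Put
$$z_I=\zeta_I(-1),\qquad w_I=\bigl(\tfrac12d_I-t\partial_t\bigr)\zeta_I(t)\Big|_{t=-1}.$$
We have $m_J=m_I+m_{J-I}+2r_I$. Evaluate (10.4) at $t=-1$. Then insert (10.4) in (10.3), and compare the constant terms of the two affine functions of the $\mathrm{val}(\alpha_j)$. We find
$$O(\alpha)=\sum_I(-q)^{r_I}\epsilon_I(\alpha)\,z_Iz_{J-I},\qquad \mathrm{ht}(\alpha)=\sum_I(-q)^{r_I}\epsilon_I(\alpha)\,(z_Iw_{J-I}-w_Iz_{J-I}).\tag{10.5}$$

The functions $\epsilon_I$ are pairwise orthogonal on $\mathfrak A$, and $z_\emptyset=1$, $w_\emptyset=0$. Applying (10.5) to $g_I$ therefore gives $SO(g_I)=2^{|I|}z_I$ and $\mathrm{Sh}(g_I)=2^{|I|}w_I$. Pairing the second formula in (10.5) with $\epsilon_{I_1}$ gives the theorem. ∎

## 11. Remarks and examples

**(11.1)** *Individual heights.* Every character $\kappa$ of $B(T)$ determines an endoscopic group. When all these groups are unramified, Fourier inversion and Theorem 3.1 express each $\mathrm{ht}_G(\mu,a,b)$ through stable heights of endoscopic groups. This is always the case for unitary groups.

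**(11.2)** *Unitary groups of any signature.* Let $G=U(n)$ in equal characteristic, with $n\geq2$, and let $\mu_d=(1^d,0^{n-d})$. Theorem 3.2 gives
$$\mathrm{Sh}(\mu_d,a)=\binom{n-2}{d-1}\mathrm{Sh}(\mu_1,a)+\binom{n-2}{d-2}\mathrm{Sh}(\mu_n,a).$$
The space attached to $\mu_n$ has relative dimension $0$. Thus the stable heights on spaces of relative dimension $d(n-d)$, vertical components included, are determined by those in dimensions $n-1$ and $0$. Similarly, for the adjoint group of type $D_n$, the stable height for a half-spin coweight is $2^{n-4}$ times the stable height for the vector coweight.

**(11.3)** *The case $n=2$, $E=F\times F$, $r=1$ of §10.* Here $\zeta_J(t)=(1-t+qt^2)/(1-t)^2$ and $w_J=3/4$. By (10.5), $\mathrm{ht}(\alpha)=3/2$ for both classes with $\epsilon_J(\alpha)=-1$. Geometrically, $Y$ is the union of the canonical lifting and a quasi-canonical lifting of level one. By Gross's formulas [Gr] they contribute $1/2$ and $1$.

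**(11.4)** The proofs of Theorems 3.1 and 10.2 are independent of each other. They lead to the same normalization of the height and to the same identity, which is our evidence for Conjecture 3.3. Neither proof extends to that conjecture: the first needs a global curve over $k$, and the second needs special divisors.
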